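\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Op}{\mathbb{O}_p}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\HOM}{\operatorname{HOM}}
\newcommand{\END}{\operatorname{END}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Categorification of small quantum groups in simply-laced Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
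In characteristic $p$, the operator $\mathsf L_1$ of the Witt algebra action on a categorified quantum group gives a $p$-differential. We prove that the resulting triangulated categories of finite cell modules categorify the small quantum group at a prime root of unity, both its positive half and its idempotented form, for every simply-laced Kac--Moody algebra and every prime. In the same generality, we prove the conjecture of Khovanov and Qi on compact modules over KLR algebras modulo numerical equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Grlj and Lauda~\cite{GL} showed that the positive Witt algebra acts by derivations on the categorified quantum group $\U=\U_Q(\mathfrak g)$ of a simply-laced Kac--Moody algebra $\mathfrak g$. One of these derivations, $\mathsf L_1$, is older than the others. In characteristic $p$ it gives a differential $\partial$ with $\partial^p=0$, and the Grothendieck groups of the associated derived categories are modules over
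\[
\Op=\mathbb Z[q]/(1+q^2+\dots+q^{2(p-1)}).
\]
This is the approach of Khovanov and Qi~\cite{Kh,Qi} to the proposal of Crane and Frenkel~\cite{CF} that quantum groups should be categorified at roots of unity.

Khovanov and Qi found the appropriate differential on the KLR algebra $R$ of a simply-laced graph, and conjectured that $(R,\partial)$ categorifies the positive half $u^+$ of the small quantum group~\cite[Conjecture 4.18]{KQ}. They proved this for $\mathfrak{sl}_2$ and checked the Serre relations in general. Elias and Qi categorified the small and the big idempotented quantum $\mathfrak{sl}_2$~\cite{EQ1,EQ2}, and Stephens treated the positive half of the big quantum $\mathfrak{sl}_3$~\cite{Ste}. We know of no such result for a graph of infinite type. There $R$ is not affine quasi-hereditary, and $u^+$ has infinitely many further relations, attached to imaginary as well as real roots.

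In this article we prove, for every simply-laced $\mathfrak g$ and every prime $p$, that
\begin{equation}\label{eq:intro}
K_0(\T(R))\cong u^+,\qquad K_0(\T(\U))\cong \dot u
\end{equation}
as $\Op$-algebras (Theorems~\ref{thm:half} and~\ref{thm:whole}). Here $\dot u$ is Lusztig's idempotented small quantum group, and $\T$ is the triangulated category generated by the words in the generating $1$-morphisms, that is, the category of finite cell modules.

Khovanov and Qi state their conjecture for the idempotent completion $\D^c(R)$ of $\T(R)$. We show that
\[
K_0(\D^c(R))=u^+\oplus\mathcal N,
\]
where $\mathcal N$ is the ideal of classes that pair to zero with every finite-dimensional module (Theorem~\ref{thm:num}). So their conjecture, as a statement about algebras, holds for all graphs modulo numerical equivalence. We do not prove that $\mathcal N=0$, and we do not treat the coproduct.

The proof never lists the relations of $u^+$. Acyclic modules form a one-sided ideal for the induction product. Hence all divided powers $F_i^{(n)}$ act on the derived category, although the objects that represent them are zero for $n\ge p$. This makes $K_0$ an integrable module of highest weight $(p-1)\rho$, and Kashiwara's theory of Demazure crystals identifies it with the Steinberg module. For Theorem~\ref{thm:num} we produce acyclic modules as cokernels of the $R$-matrices of Kang, Kashiwara and Kim~\cite{KKK}. This is modelled on the Poisson bracket on the $p$-center of De Concini, Kac and Procesi~\cite{DKP}, and the accompanying algebra follows Lusztig's quantum Frobenius~\cite[Chapter 35]{Lu}.

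\section{Preliminaries}

Throughout, $\Bbbk$ is a field of characteristic $p>0$; we allow $p=2$. Algebras and modules are graded, and $q$ is the upward shift. We fix a finite graph $\Gamma$ without loops or multiple edges, with vertex set $I$ and Cartan matrix $a_{ij}=(\alpha_i,\alpha_j)$. For a weight $\lambda$ we write $\lambda_i=\langle h_i,\lambda\rangle$.

\subsection{Quantum groups}

Let $\f$ be Lusztig's algebra over $\mathcal A=\mathbb Z[q^{\pm1}]$, generated by the divided powers $\theta_i^{(n)}$, and let $\dot{\mathbf U}$ be the idempotented quantum group over $\mathcal A$~\cite{Lu}. A subscript $p$ denotes base change to $\Op$. There $[p]=0$, and $[n]$ is a unit for $0<n<p$. The \emph{small quantum groups} are the subalgebra $u^+\subset\f_p$ generated by the $\theta_i$ and the subalgebra $\dot u\subset\dot{\mathbf U}_p$ generated by the $1_\lambda$, $E_i1_\lambda$, $F_i1_\lambda$.

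For $n\ge1$ the following relations hold in $\f$:
\begin{align}
\theta_i^{(n)}\theta_j&=\theta_j\theta_i^{(n)} && (a_{ij}=0),\label{eq:R1}\\
\theta_i^{(n)}\theta_j&=\theta_i\theta_j\theta_i^{(n-1)}-[n-1]\,\theta_j\theta_i^{(n)} && (a_{ij}=-1).\label{eq:R2}
\end{align}
On a vector of weight $\lambda$ with $\lambda_i=m$ we have
\begin{equation}\label{eq:EF}
E_i^{(a)}F_i^{(b)}=\sum_{t\ge0}\qb{a-b+m}{t}F_i^{(b-t)}E_i^{(a-t)}.
\end{equation}

The coproduct $r\colon\f\to\f\otimes\f$ sends $\theta_i$ to $\theta_i\otimes1+1\otimes\theta_i$. It is multiplicative for the product $(a\otimes b)(c\otimes d)=q^{-(|b|,|c|)}ac\otimes bd$, where $|b|$ is the weight of $b$. We write $\theta_i\otimes{}_ir(x)$ and $r_i(x)\otimes\theta_i$ for the corresponding components of $r(x)$. The operators ${}_ir$ and $r_i$ commute.

The \emph{Steinberg module} $V$ is the Weyl module over $\Op$ of highest weight $(p-1)\rho$. Thus $V=\f_p/\sum_{i,\,n\ge p}\f_p\theta_i^{(n)}$, with $\theta_i^{(n)}$ acting as $F_i^{(n)}$ and with highest weight vector $v$. It is free on its canonical basis $\{G(b)\}$. If $h(t)$ is the Hilbert series of $\f$, the Weyl--Kac formula shows that $V$ has Hilbert series
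\begin{equation}\label{eq:hilb}
h(t)/h(t^p).
\end{equation}

\subsection{KLR algebras}

Let $R=\bigoplus_\nu R_\nu$ be the KLR algebra~\cite{KL1,Rou}, with generators $e(\bi)$, $x_k$, $\psi_k$. As in~\cite{GL}, the scalars are $t_{ij}=-t_{ji}=\pm1$ for adjacent vertices and $t_{ij}=1$ for distant ones.

Choose any orientation of $\Gamma$. Put $\langle i,i\rangle=1$, put $\langle i,j\rangle=-1$ if $i\to j$, and put $\langle i,j\rangle=0$ otherwise. Then $R_\nu$ acts faithfully on $\Pol=\bigoplus_\bi\Bbbk[x_1,\dots,x_n]e(\bi)$, where $\psi_k$ acts on the summand $e(\bi)$ by
\[
\frac{1-s_k}{x_k-x_{k+1}},\qquad s_k,\qquad \pm(x_k-x_{k+1})s_k
\]
when $\langle i_k,i_{k+1}\rangle$ equals $1$, $0$, $-1$ respectively.

We write $\circ$ for the induction product, which is exact, and $P_\bi=Re(\bi)$. The Grothendieck ring of projective modules is $\f$, with $[P_\bi]=\theta_\bi$. The Grothendieck ring of finite-dimensional modules is its graded dual $\f^*$. The pairing satisfies $(\theta_\bi,[M])=\dim_qe(\bi)M$ and $(x,y'y)=(r(x),y'\otimes y)$. See~\cite{KL1} and~\cite[Section 2]{BKM}.

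\subsection{$p$-DG algebras}

A $p$-DG algebra is a graded algebra $A$ with a derivation $\partial$ of degree $2$ such that $\partial^p=0$. We use the following facts from~\cite{Qi} and~\cite[Section 2]{EQ1}, which hold equally for $p$-DG categories.

A $p$-DG module is \emph{acyclic} if it is free over $\Bbbk[\partial]/(\partial^p)$. If two terms of a short exact sequence are acyclic, so is the third. The tensor product of an acyclic $p$-complex with any $p$-complex is acyclic. In the derived category $\D(A)$ the acyclic modules are zero, and short exact sequences give triangles.

Let $\T(A)\subset\D(A)$ be the triangulated subcategory generated by the shifts of the representable modules; for $R$ these are the $P_\bi$. Its closure under summands is the category $\D^c(A)$ of compact objects. By Thomason's theorem~\cite[Corollary 2.3]{Th}, $K_0(\T(A))$ embeds in $K_0(\D^c(A))$, as the $\Op$-span of the representable modules. For a finite-dimensional $p$-complex $Y$ we have $[Y\otimes X]=\dim_qY\cdot[X]$.

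If $X$ is compact and $M$ is finite-dimensional (on each object), we set
\[
\chi(X,M)=[\mathbf R\HOM(X,M)]\in K_0(\D^c(\Bbbk))=\Op .
\]
This pairing is antilinear in $X$, and it vanishes when $M$ is acyclic.

\section{Categorification of the positive half}

\subsection{The differential}

Put $m_k(\bi)=\sum_{l<k}\langle i_l,i_k\rangle$. On the completion of $\Pol$ with respect to degree, consider the operator
\[
f(x_1,\dots,x_n)\,e(\bi)\longmapsto f\Big(\frac{x_1}{1-x_1},\dots,\frac{x_n}{1-x_n}\Big)\prod_k(1-x_k)^{m_k(\bi)}\,e(\bi).
\]
Conjugation by it is an automorphism $\Phi$ of the completion of $R$. It fixes $e(\bi)$, sends $x_k$ to $x_k/(1-x_k)$, and satisfies
\[
\Phi(\psi_ke(\bi))=\begin{cases}\psi_k(1-x_k)^{a_{i_ki_{k+1}}}e(\bi)&i_k\ne i_{k+1},\\ (1-x_{k+1})\psi_k(1-x_k)e(\bi)&i_k=i_{k+1}.\end{cases}
\]
The component of $\Phi$ of degree $2$ is the derivation
\begin{equation}\label{eq:d}
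\partial(x_k)=x_k^2,\qquad
\partial(\psi_ke(\bi))=\begin{cases}-a_{i_ki_{k+1}}\psi_kx_ke(\bi)&i_k\ne i_{k+1},\\ -(x_{k+1}\psi_k+\psi_kx_k)e(\bi)&i_k=i_{k+1}.\end{cases}
\end{equation}
It does not depend on the orientation, and it is the differential $\partial_{-1}$ of~\cite{KQ}. That $\partial$ can be exponentiated over $\mathbb Z$ was observed in~\cite{EQ3}.

The compatible differential on $\Pol$ is $\partial_0-\sum_km_k(\bi)x_k$, where $\partial_0=\sum_kx_k^2\,\partial/\partial x_k$. Its $p$-th power vanishes, so $\partial^p=0$ on $R$. More generally, adding an integer combination of dots to a differential preserves $p$-nilpotence, because $(\partial+cx_k)^p=\partial^p+(c^p-c)x_k^p$.

\begin{thm}\label{thm:half}
For every $\Gamma$ and every prime $p$, the assignment $\theta_\bi\mapsto[P_\bi]$ defines an isomorphism of $\Op$-algebras
\[
u^+\longrightarrow K_0(\T(R)).
\]
Moreover, the map $u^+\to V$, $x\mapsto xv$, is bijective. In particular $u^+$ is a direct summand of the $\Op$-module $\f_p$.
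\end{thm}

We begin with three lemmas. The first provides the inverse map. We state it for categories in order to use it again in Section~\ref{sec:whole}.

\begin{lemma}\label{lem:ch}
Let $A$ be a $p$-DG category whose morphism spaces are bounded below and finite-dimensional in each degree. Suppose that its completion has an automorphism $\Phi$, fixing objects, with $\Phi(a)=a+\partial a+(\text{terms of higher degree})$ for homogeneous $a$. Then every graded simple $A$-module admits a differential, and there is an $\Op$-linear map
\[
\ch\colon K_0(\D^c(A))\to K_0(A\text{\rm-proj})\otimes_{\mathcal A}\Op
\]
sending each representable module to its usual class.
\end{lemma}

\begin{proof}
Let $J$ be the graded Jacobson radical. Let $B=\END(X)$ for a finite direct sum $X$ of objects. Then $B/J$ is finite-dimensional and semisimple, and the powers of $J$ lie in higher and higher degrees. So the closure of $J$ is the Jacobson radical of the completion of $B$, and $\Phi$ preserves it. Taking homogeneous components gives $\partial J\subset J$.

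The center of $B/J$ lies in degree $0$, so $\partial$ kills it. Hence $\partial$ acts on $B/J$ as the commutator with an element $d$ of degree $2$. The element $d^p$ is central of positive degree, so it is zero. Thus $d$ is a differential on each simple $B$-module. A simple $A$-module $L$ with $L(X)\neq0$ equals $(A/J)(X,-)\otimes_BL(X)$, and so it inherits a differential.

Put $\ch X=\sum_L\overline{\chi(X,L)}\,[P_L]$. Here $L$ runs over the simple modules up to shift, $P_L$ is the projective cover of $L$, and dimensions are taken over the division algebra $\END(L)$. The sum is finite, and it has the stated value on representable modules.
\end{proof}

\begin{lemma}\label{lem:ideal}
Let $M$ and $N$ be $p$-DG $R$-modules. If $N$ is acyclic, so is $M\circ N$.
\end{lemma}

\begin{proof}
We have $M\circ N=\bigoplus_w\psi_w\otimes(M\boxtimes N)$, summed over shuffles $w$. Filter this by the length of $w$. At every crossing of $\psi_w$, the strand that starts on the left comes from $M$. So by~\eqref{eq:d}, modulo diagrams with fewer crossings, $\partial(\psi_w)e(\bi\bj)=\psi_w\,\omega\, e(\bi\bj)$, where $\omega$ is an integer combination of dots on the strands of $M$. The subquotients are therefore direct sums of shifts of the $p$-complexes $(e(\bi)M,\partial+\omega)\otimes e(\bj)N$, and these are acyclic.
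\end{proof}

Let $P_{i^{(n)}}$ be the $p$-DG $R_{n\alpha_i}$-module $q^{-\binom n2}\Pol$, whose differential is $\partial_0-\sum_k(k-1)x_k$. For a word $\theta$ in divided powers, let $P_\theta$ be the corresponding induction product. It is projective over $R$, of class $\theta\in\f$. Part (a) of the next lemma is from~\cite{EQ2}, and part (d) from~\cite{KQ}. Part (c) is a case of a decomposition of Sto\v si\'c, studied with differentials in~\cite{Ste}. We include proofs.

\begin{lemma}\label{lem:div}
There are finite-dimensional $p$-complexes $Y_{a,b}$ and $Y_n$, of graded dimensions $\qb{a+b}{a}$ and $[n-1]$, with the following properties.
\begin{enumerate}
\item[(a)] $P_{i^{(a)}i^{(b)}}\cong Y_{a,b}\otimes P_{i^{(a+b)}}$.
\item[(b)] If $a_{ij}=0$, then $P_{i^{(n)}j}\cong P_{ji^{(n)}}$.
\item[(c)] If $a_{ij}=-1$ and $n\ge2$, there is an exact sequence of $p$-DG modules
\[
0\to Y_n\otimes P_{ji^{(n)}}\to P_{iji^{(n-1)}}\to P_{i^{(n)}j}\to0 .
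\]
\item[(d)] $P_{i^{(n)}}$ is acyclic for $n\ge p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a $p$-DG module $M$ put $M_\theta=\HOM(P_\theta,M)$. Up to shift, this is the space of vectors of the appropriate word that are killed by the crossings inside each block of $\theta$. Its differential is $\partial+\sum_k(n_k-1)x_k$, where $n_k$ is the position of strand $k$ in its block. Natural maps $M_\theta\to M_{\theta'}$ are the same as maps $P_{\theta'}\to P_\theta$. Since $\Pol$ is faithful, identities between such maps and their differentials can be checked for $M=\Pol$.

(a) Consider the symmetric polynomials in $x_{a+1},\dots,x_{a+b}$ of degree at most $a$ in each variable. This space is stable under $\partial_0-a\sum_{k>a}x_k$. A basis of it is a basis of the $S_a\times S_b$-invariant polynomials over the symmetric ones. So multiplication identifies its tensor product with $M_{i^{(a+b)}}$ and $M_{i^{(a)}i^{(b)}}$. Take $Y_{a,b}$ to be its dual, suitably shifted.

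(b) A crossing of distant colours is invertible and is killed by $\partial$.

(c) Choose the orientation $j\to i$. Call the dots on the $i$-strands $x_1,\dots,x_n$, and the dot on the $j$-strand $y$. Put $S=\Bbbk[x]^{S_n}[y]$ and $S'=\Bbbk[x]^{S_1\times S_{n-1}}[y]$. Then
\[
\Pol_{i^{(n)}j}=(S,\partial_0),\qquad\Pol_{iji^{(n-1)}}=(S',\partial_0),\qquad\Pol_{ji^{(n)}}=(S,\partial_0+e_1),
\]
where $e_1=\sum x_k$. Let $\mathsf D\colon S'\to S$ be the composite of $n-1$ divided differences,
\[
\mathsf D(f)=\sum_k\frac{f|_{x_1\leftrightarrow x_k}}{\prod_{l\ne k}(x_k-x_l)} .
\]
It is $S$-linear, and $\mathsf D(x_1^m)$ is the complete symmetric polynomial $h_{m-n+1}$. From $\partial_0(x_k-x_l)=(x_k+x_l)(x_k-x_l)$ we get
\begin{equation}\label{eq:D}
(\partial_0+e_1)\,\mathsf D(f)=\mathsf D\big(\partial_0f-(n-2)x_1f\big).
\end{equation}

Moving $j$ to the left across $n-1$ strands gives a map $\alpha\colon M_{i^{(n)}j}\to M_{iji^{(n-1)}}$. On $\Pol$ it is the inclusion $S\subset S'$, so it commutes with the differentials. For $0\le t\le n-2$, the element $\psi_n\cdots\psi_1x_1^t$ gives a map $\beta_t\colon M_{iji^{(n-1)}}\to M_{ji^{(n)}}$. On $\Pol$ it is $f\mapsto\mathsf D(x_1^tf)$. By~\eqref{eq:D}, $\partial\beta_t=(t-n+2)\beta_{t+1}$, so the $\beta_t$ span a $p$-complex $Y_n$. The map $\alpha$ has degree $0$, the map $\beta_t$ has degree $2t-n+2$, and $\beta_t\alpha=0$. This gives the sequence in (c) as a complex.

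Moving $j$ back to the right and then applying $\mathsf D$ gives a map $\alpha'$ with $\alpha'\alpha=\pm\mathsf D\big(\prod_{k\ge2}(x_k-y)\big)=\pm1$. For $0\le s\le n-2$, the element $x_1^s\psi_1$ gives a map $\gamma_s\colon M_{ji^{(n)}}\to M_{iji^{(n-1)}}$ with
\[
\beta_t\gamma_s=\pm(h_{s+t-n+2}-y\,h_{s+t-n+1}).
\]
This is $0$ for $s+t<n-2$ and $\pm1$ for $s+t=n-2$, so the matrix $(\beta_t\gamma_s)$ is invertible. Hence, over $R$, the first map in (c) is split injective and the second is split surjective. The middle homology is projective, and its class is zero by~\eqref{eq:R2}. So it vanishes.

(d) As a $p$-complex, $P_{i^{(n)}}$ is a tensor product whose $p$-th factor is $\Bbbk[x]$ with differential $x^m\mapsto(m+1)x^{m+1}$. This factor is acyclic.
\end{proof}

\subsection{A presentation of the Steinberg module}

Let $\tilde\f$ be the $\mathcal A$-algebra generated by the $\theta_i^{(n)}$, subject only to $\theta_i^{(a)}\theta_i^{(b)}=\qb{a+b}{a}\theta_i^{(a+b)}$. It is a lattice in the free $\mathbb Q(q)$-algebra on the $\theta_i$. Let $\tilde V$ be the quotient of the free module $\tilde\f_p\,v$ by the two-sided ideal of the relations~\eqref{eq:R1} and~\eqref{eq:R2}, and by the submodule generated by the vectors $\theta_i^{(n)}v$ with $n\ge p$. We write $F_i^{(n)}$ for the action of $\theta_i^{(n)}$.

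\begin{proposition}\label{prop:pres}
The module $\tilde V$ is spanned by the vectors $\theta_\bi v$, and the canonical surjection $\tilde V\to V$ is an isomorphism.
\end{proposition}

\begin{proof}
\emph{Step 1: straightening.} We have $\theta_i^{(n)}\theta_i=\theta_i\theta_i^{(n)}$. Together with~\eqref{eq:R1} and~\eqref{eq:R2}, this moves a divided power past any letter $\theta_j$, lowering its exponent by at most one and leaving only ordinary letters on its left. The vector $\theta_i^{(n)}v$ is either zero or $\theta_i^nv/[n]!$. So the $\theta_\bi v$ span $\tilde V$, and $F_i^{(n)}\theta_\bj v=0$ once $n$ is at least $p$ plus the length of $\bj$.

\emph{Step 2: raising operators.} Give $v$ the weight $(p-1)\rho$. On the free algebra over $\mathbb Q(q)$ there are operators $E_k$ that kill $v$ and satisfy the usual commutation relations with the $F_j$. By~\eqref{eq:EF}, the $E_k^{(a)}$ preserve the lattice $\tilde\f v$. We claim that they descend to $\tilde V$.

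For $n\ge p$ we have $E_i^{(a)}\theta_i^{(n)}v=\qb{a-n+p-1}{a}\theta_i^{(n-a)}v$. The coefficient is zero if $n-a<p$.

Now let $s$ be the difference of the two sides of~\eqref{eq:R1} or~\eqref{eq:R2}, and let $y$ be a weight vector. By~\eqref{eq:EF}, $E_k^{(a)}sy=\sum_ts_tE_k^{(a-t)}y$. Here $s_t\in\tilde\f$ is a combination of the monomials obtained from those of $s$ by lowering the exponents of $\theta_k$ by $t$ in total. The same computation is valid in $\dot{\mathbf U}$, where $s=0$. So each $s_t$ vanishes in $\f$, by the triangular decomposition.

If $k=j$, then $s_1$ has weight $n\alpha_i$, where $\tilde\f$ and $\f$ agree, so $s_1=0$. If $k=i$, then $s_t$ is a combination of the monomials in the same relation with $n-t$ in place of $n$. The only linear dependence among these in $\f$ is that relation, so $s_t$ is a multiple of it. For other $k$ only $s_0=s$ occurs. The claim follows, since~\eqref{eq:EF} also moves $E_k^{(a)}$ past any left factor.

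By Step 1, $\tilde V$ is thus an integrable module for each of the algebras $\dot{\mathbf U}_p(\mathfrak{sl}_2)$, $i\in I$. The map $\tilde V\to V$ commutes with all $E_i^{(a)}$ and $F_i^{(a)}$.

\emph{Step 3: Demazure modules.} For a word $\bi=(i_1,\dots,i_r)$, let $\tilde V_\bi$ be the span of the vectors $F_{i_1}^{(a_1)}\cdots F_{i_r}^{(a_r)}v$. It is stable under all $E_k^{(a)}$, and every vector of $\tilde V$ lies in some $\tilde V_\bi$. Let $B_\bi$ be the set of nonzero elements $\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_r}^{a_r}b_0$ of the crystal of $V$, where $b_0$ is its highest element. Let $V_\bi$ be the span of the $G(b)$ with $b\in B_\bi$. We use two results of Kashiwara.
\begin{enumerate}
\item[(K1)] Each $i$-string meets $B_\bj$ in the empty set, in its highest element only, or in the whole string. Also $F_i^{(a)}V_\bj\subset V_{i\bj}$. See~\cite[Propositions 3.2.3 and 3.3.5]{Ka2}.
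\item[(K2)] Let $V^{\ge l}$ be the span of the $G(b)$ with $b$ in an $i$-string that has more than $l$ elements. It is stable under $E_i^{(a)}$ and $F_i^{(a)}$. Modulo $V^{\ge l+1}$, a string $b,\tilde f_ib,\dots,\tilde f_i^lb$ spans a Weyl module, with $G(\tilde f_i^kb)=F_i^{(k)}G(b)$. See~\cite[Section 5]{Ka1} and~\cite[Section 27.1]{Lu}.
\end{enumerate}

We show by induction on the length of the word that $\tilde V_\bi$ maps isomorphically onto $V_\bi$. Suppose this holds for $\bj$. Let $\tilde G(b)$, $b\in B_\bj$, be the corresponding basis of $\tilde V_\bj$, and let $M^{\ge l}\subset\tilde V_\bj$ be the preimage of $V^{\ge l}$. It is stable under the $E_i^{(a)}$. So $N^{\ge l}=\sum_kF_i^{(k)}M^{\ge l}$ is a submodule for the $i$-th copy of $\mathfrak{sl}_2$. We have $N^{\ge0}=\tilde V_{i\bj}$, and $N^{\ge l}=0$ for large $l$.

All weights of the integrable module $N^{\ge l}/N^{\ge l+1}$ are at most $l$. By Lusztig's symmetry~\cite[Section 41.2]{Lu}, they are also at least $-l$. Suppose that a whole string $b,\dots,\tilde f_i^lb$ lies in $B_\bj$. In this quotient $m=\tilde G(\tilde f_i^lb)$ is a lowest weight vector, so by (K2)
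\[
m=F_i^{(l)}E_i^{(l)}m=F_i^{(l)}\tilde G(b),\qquad
\tilde G(\tilde f_i^kb)=E_i^{(l-k)}m=F_i^{(k)}\tilde G(b).
\]
By (K1), the quotient is therefore spanned by the vectors $F_i^{(k)}\tilde G(b)$, where $0\le k\le l$ and $b\in B_\bj$ is the highest element of a string with $l+1$ elements. As $l$ varies, these vectors span $\tilde V_{i\bj}$. By (K1) and (K2), their images form a basis of $V_{i\bj}$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:half}}

The functor $P_{i^{(n)}}\circ-$ is exact and commutes with tensoring by $p$-complexes. By Lemma~\ref{lem:ideal} it preserves acyclic modules, so it defines a triangulated endofunctor of $\D(R)$.

We claim that it preserves $\D^c(R)$. It suffices to show that $P_{i^{(n)}}\circ P_\bj$ is compact for all $n$, which we do by induction on the length of $\bj$. Let $\bj$ be empty. For $n\ge p$ use Lemma~\ref{lem:div}(d). For $n<p$ we have $P_{i^n}\cong Y\otimes P_{i^{(n)}}$, with $\dim Y=n!$ invertible in $\Bbbk$. So $P_{i^{(n)}}$ is a summand of the compact module $Y^*\otimes P_{i^n}$. For the inductive step, write $\bj=j\bj'$ and apply $-\circ P_{\bj'}$ to part (a), (b) or (c) of Lemma~\ref{lem:div}. The functors $P_k\circ-$ preserve compact objects, since they send words to words. This proves the claim.

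By Lemma~\ref{lem:div}, these functors give an action of $\tilde\f_p$ on $K_0(\D^c(R))$ in which~\eqref{eq:R1} and~\eqref{eq:R2} hold. The class of the unit object $R_0=\Bbbk$ is killed by $\theta_i^{(n)}$ for $n\ge p$. We obtain a map $\tilde V\to K_0(\D^c(R))$ with $\theta_\bi v\mapsto[P_\bi]$. By Proposition~\ref{prop:pres} its image is $K_0(\T(R))$. Together with Lemma~\ref{lem:ch}, this gives surjections
\[
\tilde V\longrightarrow K_0(\T(R))\xrightarrow{\ \ch\ }u^+\longrightarrow V,\qquad
\theta_\bi v\mapsto[P_\bi]\mapsto\theta_\bi\mapsto\theta_\bi v .
\]
The composite is bijective by Proposition~\ref{prop:pres}, so all three maps are bijective. The middle one is multiplicative, because $P_\bi\circ P_\bj=P_{\bi\bj}$. Finally, $\f_p\to V\cong u^+$ is a retraction. \qed

\begin{remark}
The theorem shows that $u^+$ is free over $\Op$, with Hilbert series~\eqref{eq:hilb}. Over a cyclotomic field, and for graphs without odd cycles, this formula also follows from~\cite[Theorem 35.4.2]{Lu}.
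\end{remark}

\section{Compact modules and numerical equivalence}

A direct summand of a finite cell module could, a priori, have any class in $\f_p$. In this section we show that its class lies in $u^+$.

\begin{thm}\label{thm:num}
The map $\ch\colon K_0(\D^c(R))\to\f_p$ is an algebra homomorphism with image $u^+$. Its kernel $\mathcal N$ consists of the classes $x$ with $\chi(x,M)=0$ for all finite-dimensional $p$-DG modules $M$. Consequently
\[
K_0(\D^c(R))=u^+\oplus\mathcal N,\qquad K_0(\D^c(R))/\mathcal N\cong u^+ .
\]
\end{thm}

\subsection{Acyclic modules from $R$-matrices}

Let $M\neq0$ be a finite-dimensional $p$-DG module, and let $L$ be a simple $R$-submodule of it. Give $L$ a differential by Lemma~\ref{lem:ch}. The $p$-complex $\HOM_R(L,M)$ is nonzero, so it contains a nonzero closed homogeneous element, which embeds a shift of $L$ as a $p$-DG submodule. Hence $M$ has a $p$-DG filtration by simple $R$-modules, and
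\begin{equation}\label{eq:pair}
\chi(X,M)=(\overline{\ch X},[M]).
\end{equation}
This gives the description of $\mathcal N$. The same argument applies to $R_\nu\otimes R_{\nu'}$. Since $\chi(X\circ X',M)=\chi(X\boxtimes X',\operatorname{Res}M)$, it follows that $\ch$ is multiplicative.

For $c\in\mathbb F_p^I$, let $M(c)$ be the module $M$ with differential $\partial+\sum_kc_{i_k}x_k$ on $e(\bi)M$. The added element is central, so $M(c)$ is a $p$-DG module, and $(M\circ N)(c)=M(c)\circ N(c)$. Call a finite-dimensional $p$-DG module $M$ \emph{null} if every $M(c)$ is acyclic. Let $L(i)$ be the one-dimensional $R_{\alpha_i}$-module, and let $z_i\in\f^*$ be the class of the simple $R_{p\alpha_i}$-module. It is a power of $q$ times $[L(i)]^p$.

\begin{lemma}\label{lem:null}
The element $z_i$ is the class of a null module. For each $\nu$ there is an integer $d$ such that
\[
y\longmapsto\frac{z_iy-q^dyz_i}{1-q^{2p}}
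\]
maps $\f^*_\nu$ into $\f^*$ and sends classes of null modules to classes of null modules.
\end{lemma}

\begin{proof}
The elementary symmetric polynomials in $p$ variables satisfy $\partial e_k=e_1e_k-(k+1)e_{k+1}$. So the ideal $(e_1,\dots,e_{p-1})$ is stable, and
\[
Z=P_{i^{(p)}}/(e_1,\dots,e_{p-1})
\]
is a $p$-DG module. On it $e_p$ commutes with $\partial$, we have $x_k^p=\pm e_p$, and $Z(c)=Z$.

The monomials of degree less than $k$ in each $x_k$ span a subcomplex $Y$ of $Z$, and $Z=Y\otimes\Bbbk[e_p]$. The $p$-complex $Y$ is a tensor product whose last factor is free of dimension $p$. So $Z$ and $Z/e_pZ$ are acyclic. The latter is a null module of class $z_i$.

Define $\varphi_ke(\bi)$ to be $\psi_ke(\bi)$ if $i_k\neq i_{k+1}$, and $(1-(x_k-x_{k+1})\psi_k)e(\bi)$ if $i_k=i_{k+1}$. In the second case it acts on $\Pol$ as $s_k$. These intertwiners satisfy the braid relations, and dots slide through them. For a finite-dimensional $R_\nu$-module $M$, the product $\varphi_w$ that exchanges the two blocks of strands defines homogeneous homomorphisms
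\[
\mathsf R\colon M\circ Z\to Z\circ M,\qquad \mathsf R'\colon Z\circ M\to M\circ Z;
\]
see~\cite[Section 1.3]{KKK}. The degree $d$ of $\mathsf R$ depends only on $i$ and $\nu$.

The composite $\mathsf R'\mathsf R$ is induced by multiplication on $M\boxtimes Z$ by $\pm\prod(x_a-x_b)$. Here $a$ is a strand of $M$, $b$ is a strand of $Z$, and their colours are adjacent. Since $x_a$ is nilpotent and $x_b^p=\pm e_p$, this becomes invertible after inverting $e_p$. Both products are free $\Bbbk[e_p]$-modules of the same finite rank. So $\mathsf R$ is injective, its cokernel $C$ is finite-dimensional, and
\[
(1-q^{2p})[C]=z_i[M]-q^d[M]z_i .
\]

Now let $M$ be null. We have $\partial\varphi_ke(\bi)=-a_{i_ki_{k+1}}\varphi_kx_ke(\bi)$ for distinct colours, and $\partial\varphi_ke(\bi)=\varphi_k(x_{k+1}-x_k)e(\bi)$ for equal ones. Hence $\partial\varphi_w=\varphi_w\omega$, where $\omega$ is an integer combination of dots whose coefficients depend only on the colour and the block. So $\mathsf R$ is a map of $p$-DG modules $M(c')\circ Z\to Z\circ M$ for some $c'$. For every $c$ we get an exact sequence
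\[
0\to q^dM(c+c')\circ Z\to Z\circ M(c)\to C(c)\to0 .
\]
Its first two terms are acyclic by Lemma~\ref{lem:ideal}. Therefore $C$ is null.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:num}}

Fix a complex root $\zeta$ of $1+q^2+\dots+q^{2(p-1)}$. Let $U=\f\otimes_{\mathcal A}\mathbb Q(\zeta)$, and let $u\subset U$ be the subalgebra generated by the $\theta_i$. Let $W\subset U$ be the annihilator of the classes of all null modules. By~\eqref{eq:pair}, $\overline{\ch X}$ lies in $W$ for every compact $X$. The algebra $u^+$ is bar-invariant and is a direct summand of $\f_p$. So it suffices to prove that $W\subset u$ for each $\zeta$.

The space $W$ has three properties.
\begin{enumerate}
\item[(W1)] $r(W)\subset U\otimes W$. In particular $W$ is stable under the ${}_ir$.
\item[(W2)] $W$ is zero in weight $p\alpha_i$.
\item[(W3)] For a suitable $d$ on each weight space, $B_i=({}_ir^p-q^dr_i^p)/(1-q^{2p})$ preserves $\f$, and its specialization preserves $W$.
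\end{enumerate}
Indeed, (W1) follows from Lemma~\ref{lem:ideal}, because all simple modules admit differentials. The other two follow from Lemma~\ref{lem:null}, because ${}_ir$ and $r_i$ are adjoint to left and right multiplication by $[L(i)]$.

\emph{Step 1: the quotient by $u$.} The algebra $U$ is generated by the $\theta_j$ and the $\theta_j^{(p)}$. By~\eqref{eq:R1} and~\eqref{eq:R2}, $\sum_j\theta_jU$ is a two-sided ideal. Let $\pi\colon U\to\HH$ be the quotient by it. The algebra $\HH$ is generated by the $f_j=\pi(\theta_j^{(p)})$, so its weights are divisible by $p$. The algebra homomorphism $\Delta=(1\otimes\pi)r$ satisfies
\[
\Delta(\theta_j)=\theta_j\otimes1,\qquad\Delta(\theta_j^{(p)})=\theta_j^{(p)}\otimes1+1\otimes f_j .
\]

Choose monomials $\tilde g$ in the $\theta_j^{(p)}$ that lift a basis $\{g\}$ of $\HH$. By induction on the weight, $U=\sum_gu\tilde g$. Let $w=\sum x_g\tilde g$ with $x_g\in u$ not all zero. Let $\nu$ be a weight of maximal height among those of the $g$ with $x_g\ne0$. Then the component of $\Delta(w)$ in $U\otimes\HH_\nu$ is $\sum_{|g|=\nu}x_g\otimes g\neq0$.

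This has two consequences. First, $U\cong u\otimes\HH$. By Theorem~\ref{thm:half} and~\eqref{eq:hilb}, we get
\begin{equation}\label{eq:dimH}
\dim\HH_{p\gamma}=\operatorname{rank}\f_\gamma .
\end{equation}
Second, $w\in u$ whenever $\Delta(w)\in U\otimes\HH_0$. By (W1), it now suffices to show that $\pi(W)$ is zero in every nonzero weight.

Since $\zeta^{2p}=1$, the map $g\otimes x\mapsto\zeta^{-(|g|,|x|)}x\otimes g$ is an algebra isomorphism $\HH\otimes U\to U\otimes\HH$. It carries $(\pi\otimes1)r$ to $\Delta$, as one sees on generators. Hence on each weight space
\begin{equation}\label{eq:lr}
\pi\circ r_i=\pm\,\pi\circ{}_ir .
\end{equation}

\emph{Step 2: $\HH$ as a highest weight module.} Fix $\gamma\neq0$, and a weight $\mu$ with $\mu_i\ge\operatorname{ht}\gamma$ for all $i$. Regard $U$ as the Verma module of highest weight $\lambda=(p-1)\rho+p\mu$. On $U_{p\beta}$ the $i$-th weight is $p-1+pm$, where $m=\mu_i-(\alpha_i,\beta)$.

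If $\theta_ix\in U_{p\beta}$, then~\eqref{eq:EF} gives
\[
E_i^{(p)}\theta_ix=\theta_iE_i^{(p)}x+[2p+pm]\,E_i^{(p-1)}x=\theta_iE_i^{(p)}x .
\]
Also $E_i^{(p)}$ commutes with $\theta_j$ for $j\ne i$. So $E_i^{(p)}$ induces an operator $e_i$ on $\HH$. Put $\kappa=\zeta^{p^2}=\pm1$. By~\eqref{eq:EF} again, on $\HH_{p\beta}$ we have
\[
[e_i,f_j]=\delta_{ij}\qb{p-1+pm}{p}_{q=\zeta}=\delta_{ij}\,\zeta^p\kappa^m\,m .
\]
Extend $\langle\,,\rangle$ bilinearly. On $\HH_{p\beta}$, multiply $f_i$ by $\kappa^{\langle i,\beta\rangle}$, and multiply $e_i$ by $\zeta^p\kappa^{\langle\beta,i\rangle+\mu_i+1}$. The relation becomes $[e_i,f_j]=\delta_{ij}m$.

So $\HH$ is a module of highest weight $\mu$ for the Lie algebra with the Chevalley relations and no Serre relations. Its simple quotient is the irreducible $\mathfrak g$-module $L(\mu)$. By the Weyl--Kac formula and the choice of $\mu$, the weight space $L(\mu)_{\mu-\gamma}$ has dimension $\operatorname{rank}\f_\gamma$. By~\eqref{eq:dimH}, $\HH_{p\gamma}$ maps isomorphically onto it. Therefore \emph{no nonzero vector of $\HH_{p\gamma}$ is killed by all the $e_i$.}

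\emph{Step 3: $\pi(W)$ is stable under the $e_i$.} On the space of weight $\nu$ in the Verma module over $\mathbb Q(q)$,
\[
(q-q^{-1})E_i=q^{\lambda_i}\,r_i-q^{(\alpha_i,\nu)-\lambda_i-2}\,{}_ir .
\]
The two terms commute up to a factor $q^2$. The $q$-binomial theorem gives integers $n_k$ with
\[
E_i^{(p)}=\sum_{k=0}^p\frac{\pm q^{n_k}}{(q-q^{-1})^p\,[k]!\,[p-k]!}\;{}_ir^k\,r_i^{p-k}.
\]
The coefficients with $0<k<p$ are regular at $q=\zeta$, and the other two have simple poles. So
\[
E_i^{(p)}=c_pB_i+\sum_{k=0}^{p-1}c_k\,{}_ir^kr_i^{p-k},
\]
with $c_1,\dots,c_p$ regular at $\zeta$.

We may assume $\nu\ge p\alpha_i$, since otherwise all terms vanish. Then $r_i^p$ is nonzero at $\zeta$ on the monomial $\prod_j\theta_j^{(\nu_j)}$, ordered so that $i$ comes last. Since $E_i^{(p)}$ and $B_i$ preserve $\f$, the coefficient $c_0$ is regular too. By~\eqref{eq:lr}, for $w\in W$ the vector $\pi(E_i^{(p)}w)$ is a combination of $\pi(B_iw)$ and $\pi({}_ir^pw)$. Both lie in $\pi(W)$, by (W3) and (W1).

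\emph{Step 4: conclusion.} Suppose $\pi(W)_{p\gamma}$ contains a vector $\xi\ne0$, with $\gamma\neq0$ of minimal height. By (W2), $\gamma$ is not a simple root. By Step 3 and minimality, $e_i\xi=0$ for all $i$. This contradicts Step 2. Hence $W\subset u$, and Theorem~\ref{thm:num} follows from Theorem~\ref{thm:half}. \qed

\section{Categorification of the idempotented form}\label{sec:whole}

We now turn to the $2$-category $\U=\U_Q(\mathfrak g)$. We use Rouquier's presentation~\cite{Rou}, which agrees with the diagrammatic one by Brundan's theorem~\cite{Br}. The $2$-morphisms are generated by an action of $R$ on the words in the $E_i$, and by adjunctions
\[
\eta\colon1_\lambda\to F_iE_i1_\lambda,\qquad\epsilon\colon E_iF_i1_\lambda\to1_\lambda .
\]
Put $\sigma=(F_iE_j\epsilon)(F_i\psi F_i)(\eta E_jF_i)\colon E_jF_i1_\lambda\to F_iE_j1_\lambda$. One adjoins inverses to $\sigma$ for $i\ne j$, and for $i=j$ to
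\begin{equation}\label{eq:inv}
\begin{aligned}
(\sigma,\epsilon,\epsilon x,\dots,\epsilon x^{\lambda_i-1})&\colon E_iF_i1_\lambda\to F_iE_i1_\lambda\oplus1_\lambda^{\oplus\lambda_i}&&(\lambda_i\ge0),\\
(\sigma,\eta,x\eta,\dots,x^{-\lambda_i-1}\eta)&\colon E_iF_i1_\lambda\oplus1_\lambda^{\oplus-\lambda_i}\to F_iE_i1_\lambda&&(\lambda_i\le0).
\end{aligned}
\end{equation}
Here $x$ is the dot on the upward strand. The spaces of $2$-morphisms are bounded below and finite-dimensional in each degree. The split Grothendieck ring of the Karoubi envelope is $\dot{\mathbf U}$, by~\cite{KL3} together with the nondegeneracy theorem~\cite{We,Du}.

Extend $\Phi$ by
\[
\Phi(\eta)=(1-x)^{-1-\lambda_i}\eta,\qquad\Phi(\epsilon)=\epsilon\,(1-x)^{\lambda_i-1}.
\]
The two exponents cancel in each zigzag relation. The maps to be inverted change only by terms of higher degree, so they remain invertible in the completion. Thus $\Phi$ is an automorphism of the completion of $\U$. Its component of degree $2$ is a derivation $\partial$ extending~\eqref{eq:d}, with
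\[
\partial\eta=(1+\lambda_i)\,x\eta,\qquad\partial\epsilon=(1-\lambda_i)\,\epsilon x .
\]
The derivation $\partial^p$ kills the generators, and hence the adjoined inverses. So $\U$ is a $p$-DG $2$-category. Horizontal composition makes $K_0(\T(\U))$, summed over all Hom categories, an idempotented $\Op$-algebra.

\begin{remark}
On these generators $\partial$ is the operator $-\mathsf L_1$ of~\cite[Theorem 3.1]{GL} with $\mu_1=-\frac12$, provided that the coefficient $2\mu_n$ printed there for crossings of adjacent colours is read as $\mu_n$. Our proofs do not use this comparison. For $\mathfrak{sl}_2$, the next theorem and its analogue for $\D^c$ are due to Elias and Qi~\cite{EQ1}.
\end{remark}

\begin{thm}\label{thm:whole}
For every $\Gamma$ and every prime $p$, the map $\ch$ is an isomorphism of $\Op$-algebras
\[
K_0(\T(\U))\longrightarrow\dot u .
\]
\end{thm}

\begin{proof}
\emph{The commutator relations.} Consider $\sigma$ on $E_jF_i1_\lambda$. Its cup lies in weight $\lambda-\alpha_i+\alpha_j$, so differentiating the cup gives $\lambda_i-1+a_{ij}$ times a dot on the bent strand below the crossing. Differentiating the cap gives $1-\lambda_i$ times a dot on the same strand above the crossing. Adding~\eqref{eq:d}, we find $\partial\sigma=0$ for $i\ne j$. Hence $E_jF_i1_\lambda\cong F_iE_j1_\lambda$ as $p$-DG objects. For $i=j$ the three terms add up to $\lambda_i(\psi x_1-x_2\psi)=\lambda_i$ in place of the crossing, so
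\[
\partial\sigma=\lambda_i\,\eta\epsilon .
\]

Let $\lambda_i\ge0$. Since $\partial(\epsilon x^n)=(n+1-\lambda_i)\epsilon x^{n+1}$, the maps $\epsilon x^n$ with $n<\lambda_i$ span a $p$-complex $Y$ of graded dimension $[\lambda_i]$. They define a closed map $E_iF_i1_\lambda\to Y^*\otimes1_\lambda$. By~\eqref{eq:inv} it is split surjective, and $\sigma$ identifies its kernel with $F_iE_i1_\lambda$. This identification respects differentials, because $\partial\sigma$ vanishes on the kernel.

For $\lambda_i\le0$, the maps $x^n\eta$ with $n<-\lambda_i$ span a $p$-complex, and the dual argument applies. The resulting exact sequences are split once differentials are forgotten, so they remain exact under horizontal composition. Thus in $K_0(\T(\U))$
\[
[E_jF_i1_\lambda]-[F_iE_j1_\lambda]=\delta_{ij}[\lambda_i]\,[1_\lambda].
\]
In particular, $K_0(\T(\U))$ is spanned by the classes $[E_\bi F_\bj1_\lambda]$.

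\emph{The two halves.} The action of $R$ on upward strands is a homomorphism of $p$-DG algebras. So by Theorem~\ref{thm:half}, $\theta_\bi\mapsto[E_\bi1_\mu]$ is well defined on $u^+$.

For downward strands, let $a^*$ be the mate of $a\in R$ under $(\eta,\epsilon)$. The nested cups for $E_\bi1_\lambda$ have differential given by
\[
\omega=\sum_k\Big(1+\lambda_{i_k}+\sum_{l>k}a_{i_ki_l}\Big)x_k ,
\]
and the nested caps by $-\omega$. Hence $\partial(a^*)=(\partial'a)^*$, where $\partial'a=\partial a+a\omega-\omega a$. We have $\partial'x_k=x_k^2$. From~\eqref{eq:d}, we find $\partial'\psi_k=-a_{i_ki_{k+1}}x_k\psi_k$ for distinct colours, and $\partial'\psi_k=-x_k\psi_k-\psi_kx_{k+1}$ for equal ones.

So the anti-automorphism $T$ of $R$ that fixes the generators satisfies $T\partial=\partial'T$. Therefore $a\mapsto(Ta)^*$ is a homomorphism of $p$-DG algebras, which sends $e(\bj)$ to the identity of the reversed word in the $F_j$. Reversal of words preserves $u^+$. By Theorem~\ref{thm:half}, $\theta_\bj\mapsto[F_\bj1_\lambda]$ is also well defined on $u^+$.

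\emph{Conclusion.} Multiplication now gives a surjection $u^+\otimes u^+\to K_0(\T(\U))1_\lambda$. Lemma~\ref{lem:ch} gives a map $\ch\colon K_0(\T(\U))\to\dot{\mathbf U}_p$ that sends words to words, so it is an algebra homomorphism with image $\dot u$. The composite of the two maps is $x\otimes y\mapsto x^+y^-1_\lambda$. This is injective, by the triangular decomposition $\f_p\otimes\f_p\cong\dot{\mathbf U}_p1_\lambda$ of~\cite[Section 23.2]{Lu}, and because $u^+$ is a direct summand of $\f_p$. Hence $\ch$ is injective.
\end{proof}

\subsection*{Further directions}

By Thomason's theorem, $\mathcal N=0$ exactly when $\T(R)$ is idempotent complete. This is what separates Theorem~\ref{thm:num} from the conjecture of Khovanov and Qi for $\D^c(R)$. The question is not formal: for general $p$-DG algebras, the comparison of compact and finite cell modules is sensitive to the grading~\cite{Qi2}. We also leave open the analogue of Theorem~\ref{thm:num} for $\U$.

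Theorem~\ref{thm:half} transports the canonical basis of the Steinberg module to a basis of $u^+$. It would be interesting to find natural objects of $\T(R)$ that lift it, and to see whether the other operators $\mathsf L_n$ single them out.

\begin{thebibliography}{99}

\bibitem{Br} J.~Brundan, \emph{On the definition of Kac--Moody 2-category}, Math. Ann. 364 (2016).

\bibitem{BKM} J.~Brundan, A.~Kleshchev, and P.~McNamara, \emph{Homological properties of finite type Khovanov--Lauda--Rouquier algebras}, Duke Math. J. 163 (2014).

\bibitem{CF} L.~Crane and I.~Frenkel, \emph{Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases}, J. Math. Phys. 35 (1994).

\bibitem{DKP} C.~De Concini, V.~Kac, and C.~Procesi, \emph{Quantum coadjoint action}, J. Amer. Math. Soc. 5 (1992).

\bibitem{Du} B.~Dupont, \emph{Rewriting modulo isotopies in Khovanov--Lauda--Rouquier's categorification of quantum groups}, arXiv:1907.09901.

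\bibitem{EQ1} B.~Elias and Y.~Qi, \emph{An approach to categorification of some small quantum groups II}, arXiv:1302.5478.

\bibitem{EQ2} B.~Elias and Y.~Qi, \emph{A categorification of quantum $\mathfrak{sl}(2)$ at prime roots of unity}, arXiv:1503.05114.

\bibitem{EQ3} B.~Elias and Y.~Qi, \emph{Actions of $\mathfrak{sl}_2$ on algebras appearing in categorification}, arXiv:2103.00048.

\bibitem{GL} J.~Grlj and A.~D.~Lauda, \emph{Action of the Witt algebra on categorified quantum groups}, arXiv preprint, July 2025.

\bibitem{KKK} S.-J.~Kang, M.~Kashiwara, and M.~Kim, \emph{Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras}, Invent. Math. 211 (2018).

\bibitem{Ka1} M.~Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. 69 (1993).

\bibitem{Ka2} M.~Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).

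\bibitem{Kh} M.~Khovanov, \emph{Hopfological algebra and categorification at a root of unity: the first steps}, J. Knot Theory Ramifications 25 (2016).

\bibitem{KL1} M.~Khovanov and A.~D.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009).

\bibitem{KL3} M.~Khovanov and A.~D.~Lauda, \emph{A categorification of quantum $\mathfrak{sl}(n)$}, Quantum Topol. 1 (2010).

\bibitem{KQ} M.~Khovanov and Y.~Qi, \emph{An approach to categorification of some small quantum groups}, Quantum Topol. 6 (2015).

\bibitem{Lu} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Qi} Y.~Qi, \emph{Hopfological algebra}, Compos. Math. 150 (2014).

\bibitem{Qi2} Y.~Qi, \emph{Stable cellularity in hopfological algebra}, arXiv:2609.28295.

\bibitem{Rou} R.~Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem{Ste} A.~Stephens, \emph{A categorification of quantum $\mathfrak{sl}_3$ at a prime root of unity}, Ph.D. thesis, University of Oregon.

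\bibitem{Th} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. 105 (1997).

\bibitem{We} B.~Webster, \emph{Unfurling Khovanov--Lauda--Rouquier algebras}, arXiv:1603.06311.

\end{thebibliography}

\end{document}
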